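\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\ran}{ran}
\newcommand{\bA}{\mathbb A}\newcommand{\bB}{\mathbb B}\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}\newcommand{\bE}{\mathbb E}\newcommand{\bF}{\mathbb F}
\newcommand{\bH}{\mathbb H}\newcommand{\bK}{\mathbb K}\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}\newcommand{\bS}{\mathbb S}\newcommand{\bT}{\mathbb T}
\newcommand{\bX}{\mathbb X}\newcommand{\bY}{\mathbb Y}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}\newcommand{\cF}{\mathcal F}
\newcommand{\rs}{{\upharpoonright}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
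\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The tree property at all double successor cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from infinitely many supercompact cardinals, we build a model of ZFC in which $\delta^{++}$ has the tree property for every infinite cardinal $\delta$. This extends Golshani's theorem on the regular even cardinals. It shows that the tree property can hold simultaneously at all regular cardinals above $\aleph_1$ other than the successors of singular cardinals.
\end{abstract}

\maketitle

\section{Introduction}

A cardinal $\kappa$ has the tree property, written $\TP(\kappa)$, if it is regular and every tree of height $\kappa$ with levels of size less than $\kappa$ has a cofinal branch. A counterexample is called an Aronszajn tree. Classical theorems of K\"onig, Aronszajn and Specker say, respectively, that
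\begin{itemize}
\item $\TP(\aleph_0)$ is true,
\item $\TP(\aleph_1)$ is false,
\item $\TP(\delta^{++})$ is false whenever $2^\delta=\delta^+$.
\end{itemize}
Magidor asked whether all regular cardinals above $\aleph_1$ can have the tree property at once.

One line of work concerns initial segments of the cardinals. Mitchell \cite{mitchell} obtained the tree property at $\aleph_2$, Abraham \cite{abraham} at $\aleph_2$ and $\aleph_3$, and Cummings and Foreman \cite{cf} at all $\aleph_n$ with $2\le n<\omega$. Neeman \cite{neeman} added $\aleph_{\omega+1}$, and Unger \cite{unger3} reached all regular cardinals in $[\aleph_2,\aleph_{\omega\cdot2})$. The longest known interval is $[\aleph_2,\aleph_{\omega^2+3}]$, with $\aleph_{\omega^2}$ strong limit. It is due to Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{six}.

A second line of work concerns patterns running through all the cardinals. In \cite{golshani}, Golshani produced a model with the tree property at every regular even cardinal above $\aleph_0$, that is, at every second double successor. We obtain all double successors, from the hypothesis that Cummings and Foreman used for the $\aleph_n$'s.

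\begin{theorem}\label{main}
Assume that $\kappa$ is supercompact and that there are infinitely many supercompact cardinals above it. Then some generic extension $W$ of $V$ satisfies:
\begin{enumerate}
\item[(a)] $\kappa$ remains inaccessible.
\item[(b)] $\TP(\delta^{++})$ holds for every infinite cardinal $\delta<\kappa$.
\item[(c)] If $0<\xi<\kappa$ and $\delta=\aleph_{\omega^2\cdot\xi}$, then $\delta$ is strong limit and $2^\delta=\delta^{++}$.
\end{enumerate}
Thus $W_\kappa$ satisfies ZFC together with $\TP(\aleph_{\alpha+2})$ for every ordinal $\alpha$.
\end{theorem}

\begin{corollary}\label{cor}
Relative to infinitely many supercompact cardinals, it is consistent that the tree property holds at every regular cardinal above $\aleph_1$ which is not the successor of a singular cardinal.
\end{corollary}

\begin{remark}
This falls short of a full answer to Magidor's question, since we obtain nothing at successors of singular cardinals. In fact $\TP(\aleph_{\omega^2+1})$ fails in $W$ (Remark \ref{last}), so our theorem does not subsume that of \cite{six}. For results on many successors of singulars see \cite{gh} and \cite{jp}.

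In the model of \cite{golshani} every singular cardinal is strong limit, whereas $\aleph_\omega$ is not strong limit in $W$. Our hypothesis is also stronger than the one in \cite{golshani}. Some increase is unavoidable, because two successive cardinals with the tree property yield an inner model with a Woodin cardinal (see the introduction of \cite{six}).
\end{remark}

The cardinals of $W$ come in blocks of length $\omega$, placed along a Radin club. Some blocks are produced by a preparation and the others by collapses interleaved in the Radin forcing. Blocks of the two kinds meet at successors of singular cardinals, a layout taken from \cite{unger3} and \cite{six}. Two ingredients allow us to continue it through all the ordinals. The first is Lemma \ref{preserve}, which makes the tree property indestructible under all sufficiently centered forcings, so that quotients of Radin forcing never need to be analyzed. The second is a supercompact Radin forcing which interleaves arbitrary sufficiently distributive posets and needs no guiding generic. It rests on the idea of Foreman and Woodin \cite{fw} of guiding the collapses by an ultrafilter read off from a single condition.

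Section \ref{s2} contains the preservation lemmas. Section \ref{s3} treats the forcing that produces one block. In Section \ref{s4} we develop the Radin forcing and prove Theorem \ref{main}.

We write $p\le q$ when $p$ is stronger than $q$. A poset is $\sigma$-closed if its decreasing sequences of length less than $\sigma$ have lower bounds; here $\sigma$ may be singular. Statements about new sequences refer to sequences of ordinals. We write $N[\bP]$ for an extension of $N$ by a $\bP$-generic filter. If $\bQ$ is a projection of $\bP$, we regard $N[\bQ]$ as a submodel of a suitable $N[\bP]$, obtained by forcing with the quotient.

\section{Preservation lemmas}\label{s2}

The facts in the first lemma can be found in \cite{cummings}.

\begin{lemma}\label{standard}
\begin{enumerate}
\item[(a)] (Easton's lemma) Let $\sigma$ be regular and uncountable, $\bP$ be $\sigma$-c.c.\ and $\bE$ be $\sigma$-closed. Then $\bP$ is $\sigma$-c.c.\ in $V[\bE]$, and all ${<}\sigma$-sequences of $V[\bP\times\bE]$ lie in $V[\bP]$.
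\item[(b)] (Term forcing) Suppose $\bP$ forces that $\dot\bE$ is $\sigma$-closed. Order the names for elements of $\dot\bE$ by what the trivial condition forces. The resulting poset $\bar\bE$ is $\sigma$-closed, and $\bP*\dot\bE$ is a projection of $\bP\times\bar\bE$.
\item[(c)] (Absorption) Let $\rho$ be regular, $\theta>\rho$ inaccessible, and $\bT$ a separative $\rho$-closed poset of size at most $\theta$. Then $\bT\times\Col(\rho,\theta)$ is forcing equivalent to $\Col(\rho,\theta)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Unger {\cite[Lemma 2.4]{unger2}}]\label{approx}
Let $\sigma$ be regular and uncountable, $\bP\times\bP$ be $\sigma$-c.c., and $\cf(\Lambda)\ge\sigma$. Then $\bP$ adds no new subset of $\Lambda$ whose proper initial segments all lie in the ground model. In particular it adds no cofinal branch to a tree of height $\Lambda$.
\end{lemma}

\begin{lemma}[Kurepa; see {\cite[Proposition 7.9]{kanamori}}]\label{kurepa}
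If $\sigma<\Lambda$ are cardinals and $\Lambda$ is regular, then every tree of height $\Lambda$ with levels of size less than $\sigma$ has a cofinal branch.
\end{lemma}

The next lemma is a form of Unger's splitting argument from \cite{unger1}. Compare also his lemma on systems in \cite[Section 2]{six}.

\begin{lemma}\label{split}
Let $\sigma<\Lambda$ be regular and uncountable, with $2^\tau\ge\Lambda$ for some $\tau<\sigma$. Let $\bS$ be $\sigma$-c.c.\ and $\bF$ be $\sigma$-closed. In $V[\bS]$, let $\langle Z_\delta:\delta<\Lambda\rangle$ be a sequence of sets of size less than $\Lambda$. In $V[\bS\times\bF]$, let $\Phi$ be a family of fewer than $\sigma$ subsets of $\Lambda$, none of them in $V[\bS]$. Then there are unboundedly many $\delta<\Lambda$ such that $g\cap\delta\notin Z_\delta$ for all $g\in\Phi$.
\end{lemma}

\begin{proof}
Otherwise some $(s,f)$ forces that $\langle\dot g_k:k<\chi\rangle$ enumerates such a family, where $\chi<\sigma$, and that for every $\delta\ge\delta_0$ there is $k$ with $\dot g_k\cap\delta\in\dot Z_\delta$. Say that $(s',f_0,f_1)$ \emph{splits $k$ at $\eta$} if $(s',f_0)$ and $(s',f_1)$ decide ``$\eta\in\dot g_k$'' in opposite ways.

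For each $k$, every triple $(s',f_0,f_1)\le(s,f,f)$ has an extension which splits $k$ somewhere. Indeed, since $\dot g_k$ is forced to lie outside $V[\bS]$, some $(s'',f_0',f_0'')\le(s',f_0,f_0)$ splits $k$ at some $\eta$. Extend $(s'',f_1)$ to decide ``$\eta\in\dot g_k$'', and keep whichever of $f_0',f_0''$ gives the other answer.

Repeat this step along a maximal antichain below $s$, taking lower bounds in $\bF$ at limit stages, and do so for each $k$ in turn. This takes fewer than $\sigma$ steps. Hence for every $f'\le f$ there are $f_0,f_1\le f'$ and a bound $\eta<\Lambda$ such that, for each $k$, densely many $s'\le s$ make $(s',f_0,f_1)$ split $k$ below $\eta$.

Take $\tau$ least with $2^\tau\ge\Lambda$, so that $2^{<\tau}<\Lambda$. Build a tree of conditions $\langle f_r:r\in{}^{\le\tau}2\rangle$ below $f$, using the last paragraph at successor steps. Choose $\delta\in[\delta_0,\Lambda)$ above all the bounds used. Now force with $\bS$ below $s$. For each $r\in({}^\tau2)^V$ there is a pair $(k,z)\in\chi\times Z_\delta$ such that some extension of $f_r$ forces $\dot g_k\cap\delta=z$. Two different $r$ give the same pair, which contradicts the splitting at the node where they diverge.
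\end{proof}

Call a poset \emph{${<}\sigma$-centered} if it is a union of fewer than $\sigma$ centered sets. Honzik and Stejskalov\'a \cite{hs} showed that the tree property in Mitchell's model survives forcings with a suitable chain condition which belong to the intermediate Cohen extension. The next lemma requires centeredness, but does not restrict where the forcing lives.

\begin{lemma}\label{preserve}
Let $\bS,\bX,\bF,\bY$ be posets in a model $U$, and let $W=U[\bS]$. Let $\sigma<\Lambda$ be regular and uncountable in $W$, with $2^\tau\ge\Lambda$ in $U$ for some $\tau<\sigma$. Assume:
\begin{enumerate}
\item In $W$, $\bX$ adds no ${<}\sigma$-sequences and $\bX\times\bX$ is $\Lambda$-c.c.
\item In $U[\bX]$, $\bF$ is $\sigma$-closed and $\bS\times\bY\times\bY$ is $\sigma$-c.c.
\item In a generic extension of $W[\bX\times\bF\times\bY]$ there is an elementary embedding $j:W\to W^*$ with critical point $\Lambda$, such that every subset of $\Lambda$ in $W^*$ lies in $W[\bX\times\bF\times\bY]$.
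\end{enumerate}
Then in $W$ every ${<}\sigma$-centered poset forces $\TP(\Lambda)$.
\end{lemma}

\begin{proof}
Put $W_1=W[\bX]$, $W_2=W_1[\bF]$ and $W_3=W_2[\bY]$. By Easton's lemma, $W_2$ has the same ${<}\sigma$-sequences as $W$, and $\bY\times\bY$ is $\sigma$-c.c.\ in $W_2$. In particular $\cf(\Lambda)\ge\sigma$ in $W_3$.

Suppose the conclusion fails. Then in $W$ there are a complete Boolean algebra $\mathcal B$, ultrafilters $U_i$ ($i<\chi$, where $\chi<\sigma$) covering $\mathcal B\setminus\{0\}$, and a name $\dot T$ for a $\Lambda$-Aronszajn tree. As $\mathcal B$ is $\sigma$-c.c., we may assume that level $\delta$ of $\dot T$ is contained in $J_\delta=[w_\delta,w_{\delta+1})$, where these intervals partition $\Lambda$ in increasing order. For $v\in J_\delta$ let
\[
g_{i,v}=\{u<w_\delta:\|u<_{\dot T}v\|\in U_i\}.
\]
Call an unbounded $g\subseteq\Lambda$ a \emph{thread} if it has at most one point in each $J_\delta$, and there is $i$ such that $g\cap w_\delta=g_{i,v}$ whenever $v\in g\cap J_\delta$. All proper initial segments of a thread lie in $W$. So by Lemma \ref{approx}, threads in $W_3$ belong to $W_2$, and threads in $W_1$ belong to $W$.

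In $W^*$, let $\dot z$ be a $j(\mathcal B)$-name for a node on level $\Lambda$ of $j(\dot T)$. For $u<\Lambda$ and $i<\chi$ put
\[
b_u=\|u<_{j(\dot T)}\dot z\|,\qquad g_i=\{u<\Lambda:b_u\in j(U_i)\}.
\]
By (3), $\langle g_i:i<\chi\rangle\in W_3$. The $b_v$ with $v\in J_\delta$ are pairwise disjoint with supremum $1$, and for $u<w_\delta$ we have $b_v\wedge b_u=b_v\wedge j(\|u<_{\dot T}v\|)$. Hence every unbounded $g_i$ is a thread.

By the chain condition of $\bY$, there is in $W_2$ a family $\Phi$ of fewer than $\sigma$ threads which contains every unbounded $g_i$. The set $\Phi\cap W_1$ is a subset of $W$ of size less than $\sigma$, so it belongs to $W$. Let $K\in W$ be its union. Then $|K\cap J_\gamma|<\sigma$ for all $\gamma$.

Apply Lemma \ref{split} over $U[\bX]$ to $\Phi\setminus W_1$ and the sets $Z_\delta=\{g_{i,v}\cap\delta:i<\chi,\ v\in J_\delta\}$. We find $\delta$ such that $J_\delta$ meets no member of $\Phi\setminus W_1$, and we may take it so large that $J_\delta$ meets no bounded $g_i$.

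We claim that $u\in K$ whenever $b_u\ne0$. Choose $v\in J_\delta$ with $b_u\wedge b_v\neq0$, and then $i<\chi$ with $b_u\wedge b_v\in j(U_i)$. Then $u,v\in g_i$, so $g_i\in\Phi\cap W_1$ by the choice of $\delta$. This proves the claim.

Thus for each $\gamma<\Lambda$, the algebra $j(\mathcal B)$ forces that some node on level $\gamma$ lies, together with all its predecessors, in $K\cap w_{\gamma+1}$. This set is fixed by $j$, so $\mathcal B$ forces the same about $\dot T$. Therefore $\dot T$ is forced to have a downward closed subtree of height $\Lambda$ with levels of size less than $\sigma$. By Lemma \ref{kurepa} it has a cofinal branch, a contradiction.
\end{proof}

\section{Iterated Mitchell forcing and its properties}\label{s3}

The forcing of this section is a variant of those in \cite{abraham}, \cite{cf} and \cite{neeman}. Large collapses take the place of posets guessed by a Laver function.

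\begin{definition}
Let $\mu<\rho<\Lambda$, with $\rho$ regular and $\Lambda$ inaccessible, and let $\ell:\Lambda\to\Lambda$ satisfy $\ell(\gamma)\ge\gamma$. Let $\bA$ be $\Add(\mu,\Lambda)$ as computed in some inner model of ZFC in which $\mu$ is regular, and assume that $\bA$ is $\rho$-c.c.
\begin{enumerate}
\item[(a)] $\bT$ is the set of functions $t$ on $[\rho,\Lambda)$ such that $t(\gamma)$ is a nice $\bA\rs\gamma$-name for a condition in $\Col(\rho,\ell(\gamma))$, and is empty for all but fewer than $\rho$ many $\gamma$.
\item[(b)] $\bM=\bM(\bA,\rho,\Lambda,\ell)$ is the set $\bA\times\bT$, where $(a',t')\le(a,t)$ iff $a'\le a$ and $a'\rs\gamma\Vdash t'(\gamma)\supseteq t(\gamma)$ for all $\gamma$.
\item[(c)] In $\bT$, we let $t'\le t$ iff $(\emptyset,t')\le(\emptyset,t)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{mitchell}
\begin{enumerate}
\item[(a)] $\bM$ has size $\Lambda$ and is $\Lambda$-c.c. The poset $\bT$ is separative and $\rho$-directed closed, and $\bM$ is a projection of $\bA\times\bT$. Forcing with $\bM$ preserves $\rho$ and makes $\Lambda=\rho^+$.
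\item[(b)] Let $\rho\le\gamma<\Lambda$. The quotient $\bM/(\bM\rs\gamma)$ is a projection of
\[
\bA\rs[\gamma,\Lambda)\times\Col(\rho,\ell(\gamma))^{V[\bA\rs\gamma]}\times\bT',
\]
where $\bT'$ is a $\rho$-closed poset of $V[\bA\rs\gamma]$. The generic for the middle factor is coordinate $\gamma$ of the $\bM$-generic.
\item[(c)] Let $G$ be $\bM$-generic. The quotient $(\bA\times\bT)/G$ is equivalent to the suborder $\{t:(\emptyset,t)\in G\}$ of $\bT$. Every decreasing sequence in this suborder which has length less than $\rho$ and belongs to $V$ has a lower bound in it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The chain condition is a $\Delta$-system argument, and lower bounds in $\bT$ are coordinatewise unions. Separativity of $\bM$ and $\bT$ follows from that of the collapses. If $(a',t')\le(a,t)$ in $\bM$, let $t''(\gamma)$ name $t'(\gamma)$ if $a'\rs\gamma$ is in the generic filter, and $t(\gamma)$ otherwise. Then $t''\le t$ and $(a',t'')$ is equivalent to $(a',t')$, so the identity is a projection. Easton's lemma shows that $\rho$ is preserved, and coordinate $\gamma$ collapses $\gamma$ to $\rho$.

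(b) Evaluate the names at coordinates $\ge\gamma$ by the $\bA\rs\gamma$-generic. This identifies the quotient with the poset defined in the same way in $V[\bA\rs\gamma]$ on the interval $[\gamma,\Lambda)$; by the $\rho$-c.c., supports in that model are covered by supports in $V$. Coordinate $\gamma$ now carries an actual collapse condition. Let $\bT'$ be the term part above $\gamma$ and argue as in (a).

(c) We have $(a,t)\in G$ iff both $(a,\emptyset)$ and $(\emptyset,t)$ are in $G$, which gives the first assertion. Given a sequence $\langle t_i\rangle\in V$ as stated, some condition in $G$ forces all $(\emptyset,t_i)$ into $G$. By separativity it lies below all of them. It therefore lies below $(\emptyset,t)$, where $t$ is the coordinatewise union.
\end{proof}

\begin{definition}
A \emph{ladder} is an increasing sequence $\vec\lambda=\langle\lambda_n:n<\omega\rangle$ of inaccessible cardinals such that $\nu=\sup_n\lambda_n$ satisfies $2^\nu=\nu^+$, and for each $n$ the poset $\Add(\lambda_n,\lambda_{n+2})$ forces that $\lambda_n$ is $\lambda_{n+3}$-supercompact.
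\end{definition}

For the rest of this section, work in a model $N$ with a ladder $\vec\lambda$, whose supremum is $\nu$. Let $\mu<\rho<\lambda_0$ with $\rho$ regular, and let $\bA_0$ be the poset $\Add(\mu,\lambda_0)$ of an inner model. Assume that $\bA_0$ is $\rho$-c.c.\ in $N$. Put $\lambda_{-1}=\rho$ and
\[
\bA_n=\Add(\lambda_{n-2},\lambda_n)^N\qquad(n\ge1).
\]
For $\gamma<\lambda_n$, let $\ell_n(\gamma)$ be the least $\theta\in[\gamma,\lambda_n)$ such that $\gamma$ is not $\theta$-supercompact in $N$, and let $\ell_n(\gamma)=\gamma$ if there is no such $\theta$. Functions of this kind go back to Menas \cite{menas}.

\begin{definition}
Let $\bC_0$ be trivial. Given $\bC_n$, let $\bM_n=\bM(\bA_n,\lambda_{n-1},\lambda_n,\ell_n)$, computed in $N[\bC_n]$, and let $\bT_n$ be its term part. Let $\bar\bT_n\in N$ be the term forcing of nice $\bC_n$-names for elements of $\bT_n$. Let $\bC_{n+1}$ be the set $\bC_n\times\bA_n\times\bar\bT_n$, ordered as a dense subset of $\bC_n*\dot\bM_n$. Finally, let $\bC=\bC(\bA_0,\rho,\vec\lambda)$ be the inverse limit of the $\bC_n$, and let
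\[
\bE_n=\prod_{k>n}\bA_k\times\prod_{k\ge n}\bar\bT_k
\]
with full support.
\end{definition}

By induction, for $n\ge1$ the poset $\bC_n$ has size $\lambda_{n-1}$ and is $\lambda_{n-1}$-c.c., while $\bA_n$ is $\lambda_{n-1}$-Knaster. So $\bM_n$ is well defined.

\begin{lemma}\label{chain}
\begin{enumerate}
\item[(a)] For every $n\ge 0$, $\bC$ is a projection of $(\bC_n\times\bA_n)\times\bE_n$. The first factor is $\lambda_{n-1}$-c.c.\ and the second is $\lambda_{n-1}$-closed.
\item[(b)] $\bC$ and $\bE_n$ have size at most $\nu^+$. Forcing with $\bC$ preserves $\rho$ and makes $\lambda_n=\lambda_{n-1}^+$ for all $n$.
\item[(c)] If $\bA_0=\Add(\mu,\lambda_0)^N$, then $\bC$ is $\mu$-directed closed.
\end{enumerate}
\end{lemma}

\begin{proof}
For the projection, suppose $p'\le p$ in $\bC$, with coordinates $(a'_k,t'_k)$ and $(a_k,t_k)$. For $k\ge n$, replace $t_k'(\gamma)$ by a name which agrees with it when $p'\rs k$ and $a_k'\rs\gamma$ are in the generic filters, and with $t_k(\gamma)$ otherwise. The result is equivalent to $p'$ in $\bC$ and lies below $p$ in the product. The rest of (a) and (b) follows from Lemmas \ref{standard} and \ref{mitchell}(a). For (c), take unions on the Cohen coordinates. On the other coordinates take a name for the union if that is a condition, and for $\emptyset$ otherwise. Induction on $k$ shows that this is a lower bound.
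\end{proof}

\begin{theorem}\label{block}
In $N$, let $\bB=\Add(\lambda_2,\zeta)$ for some $\zeta$, and let $\bE$ be $\nu$-closed. Let $W$ be a model of ZFC with
\[
N[\bC\times\bB]\subseteq W\subseteq N[\bC\times\bB\times\bE].
\]
\begin{enumerate}
\item[(a)] Let $n\ge1$. In $W$, every ${<}\lambda_{n-1}$-centered poset of size at most $\lambda_n$ forces $\TP(\lambda_n)$.
\item[(b)] Suppose that, in $N$, $\sigma\in(\mu,\rho]$ is regular, $\bS$ and $\bH$ are posets of size less than $\lambda_0$, $\bS\times\bA_0$ is $\sigma$-c.c., and $\bH$ is $\sigma$-closed. Then $\bS\times\bH$ forces $\TP(\lambda_0)$ over $W$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove both parts together. In (b) put $n=0$, and assume that $\bS$ and $\bH$ have rank less than $\lambda_0$. In (a) put $\sigma=\lambda_{n-1}$, and for the moment let $\bS$ and $\bH$ be trivial. Write $\Lambda=\lambda_n$.

\medskip\noindent\emph{Step 1: reduction.}
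Apply Lemma \ref{chain}(a) at $n+2$ and Easton's lemma. Here $\bB$ goes with the closed factor if $n<2$, and with the $\lambda_{n+1}$-c.c.\ factor otherwise. We see that each subset of $\Lambda$ in $W[\bS\times\bH]$ lies in a submodel of the form
\begin{equation}\label{reduced}
N[\bC_{n+2}\times\bA_{n+2}\times(\bB\rs y)\times\bS\times\bH],
\end{equation}
where $y\in N$ has size less than $\lambda_{n+1}$, and $y=\emptyset$ if $n<2$. A counterexample to the theorem consists of a poset (trivial in (b)), its centered pieces, a name for an Aronszajn tree, and bounds for the levels. It is coded by a subset of $\Lambda$, and is also a counterexample in any inner model containing the code. So it suffices to verify the hypotheses of Lemma \ref{preserve} for the model \eqref{reduced}. From now on we call this model $W$, and we write $\bB$ for $\bB\rs y$.

We distribute $\bB$ among the other factors.
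\begin{itemize}
\item Let $\bD=\bA_{n+2}\times\bB$ if $n=2$, and $\bD=\bA_{n+2}$ otherwise.
\item Let $\bZ=\bA_{n+1}\times\bB$ if $n=3$, and $\bZ=\bA_{n+1}$ otherwise.
\item If $n\ge4$, redefine $\bS$ to be $\bB$.
\end{itemize}
In $N$ we have $\bD\cong\Add(\Lambda,\lambda_{n+2})$ and $\bZ\cong\Add(\lambda_{n-1},\lambda_{n+1})$. Let $U$ be the model obtained from \eqref{reduced} by omitting the factor $\bS$, so that $W=U[\bS]$.

\medskip\noindent\emph{Step 2: the posets $\bX$, $\bF$, $\bY$.}
Let $N_1=N[\bD]$ and $\theta=\lambda_{n+3}$. Since $\bD$ is $\Lambda$-closed, $N_1$ and $N$ have the same ${<}\Lambda$-sequences, and so do $N_1[\bC_{n+1}]$ and $N[\bC_{n+1}]$. In particular, the definitions of $\ell_n$ and $\bC_{n+1}$ give the same objects in $N_1$.

In $N_1$, let $j:N_1\to M$ be the ultrapower by a normal fine measure on $P_\Lambda(\theta)$, chosen with $j(\Lambda)$ least possible. In $M$, the cardinal $\Lambda$ is $\theta'$-supercompact for all $\theta'<\theta$. It is not $\theta$-supercompact there, since a witnessing measure would give a smaller value of $j(\Lambda)$. Hence $j(\ell_n)(\Lambda)=\theta$.

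Separating the Cohen coordinates in the range of $j$ from the others, write
\[
j(\bZ)\cong\bZ\times\bX,\qquad j(\bA_n)\cong\bA_n\times\bY_0,\qquad j(\bS)\cong\bS\times\bY_1,
\]
where $j$ corresponds to the inclusion of the first factor. For $n<4$ the poset $\bY_1$ is trivial. Let $\bY=\bY_0\times\bY_1$. Note that $\bX$ is a poset of the form $\Add(\lambda_{n-1},\cdot)$ in $N_1$.

We have $j(\bM_n)\rs\Lambda=\bM_n$. By Lemma \ref{mitchell}(b), $j(\bM_n)/\bM_n$ is a projection of $\bY_0\times\bK\times\bT'$, where $\bK=\Col(\lambda_{n-1},\theta)$ and $\bT'$ are $\lambda_{n-1}$-closed posets of $M[\bC_n\times\bA_n]$. Let $\bF_0$ be the quotient $(\bA_{n+1}\times\bT_{n+1})/\bM_{n+1}$, in the form given by Lemma \ref{mitchell}(c). Put $\bF=\bF_0\times\bK\times\bT'$.

\medskip\noindent\emph{Step 3: hypotheses (1) and (2).}
The model $W[\bX]$ is an extension of $N_1$ by a projection of
\begin{equation}\label{product}
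(\bC_n\times\bA_n\times\bS)\times(\bar\bT_n\times\bar\bT_{n+1}\times\bZ\times\bX\times\bH).
\end{equation}
The second factor is $\sigma$-closed in $N_1$. The first is $\sigma$-c.c.\ in $N_1$, even after multiplication by $\bY\times\bY$. For $n\ge1$ this holds because $\bA_n$, $\bS$ and $\bY$ are $\sigma$-Knaster. For $n=0$, note that $\bS\times\bA_0\times\bA_0\cong\bS\times\bA_0$ is $\sigma$-c.c.\ in $N_1$. Hence $\bS\times j(\bA_0)\times j(\bA_0)$ is $\sigma$-c.c.\ in $M$, and so in $N_1$ by the closure of $M$.

Apply Easton's lemma to \eqref{product}. It shows that $\sigma$ is regular in $W[\bX]$, that $\bX$ adds no ${<}\sigma$-sequences to $W$, and that $\bS\times\bY\times\bY$ is $\sigma$-c.c.\ in $U[\bX]$. With $\bS$ omitted, it shows that every ${<}\sigma$-sequence of $U[\bX]$ lies in $N_1[\bC_n\times\bA_n]$. Such a sequence therefore lies in both $N[\bC_{n+1}]$ and $M[\bC_n\times\bA_n]$. By Lemma \ref{mitchell}(c) and the closure of $\bK\times\bT'$, the poset $\bF$ is $\sigma$-closed in $U[\bX]$.

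The model $W$ is also an extension of $N_1$ by a projection of
\[
(\bC_{n+1}\times\bZ\times\bS\times\bH)\times\bar\bT_{n+1}.
\]
The last factor is $\Lambda$-closed, $\bC_{n+1}$ is $\Lambda$-c.c., and $\bZ,\bS,\bH,\bX$ are $\Lambda$-Knaster. So in $W$, $\Lambda$ is regular and $\bX\times\bX$ is $\Lambda$-c.c. Finally, $\bA_n$ adds $\Lambda$ subsets to an ordinal below $\sigma$, so $2^\tau\ge\Lambda$ in $U$ for some $\tau<\sigma$.

\medskip\noindent\emph{Step 4: hypothesis (3).}
Let $N_2=N_1[\bC_{n+1}]$ and $\bP=\bZ\times\bS\times\bH$. Then $W[\bX\times\bF\times\bY]$ is an extension of $N_2$ by
\[
\bT_{n+1}\times\bK\times\bT'\times\bY_0\times j(\bP).
\]
Let $g$ be the generic for the first factor. The poset $\bT_{n+1}$ belongs to $M[\bC_{n+1}]$ and has size less than $\theta$. By Lemma \ref{mitchell}(a) and Easton's lemma, $\bK$ is still $\Col(\lambda_{n-1},\theta)$ in that model. So absorption converts the generic for $\bT_{n+1}\times\bK$ into a generic for $\bK$ from which $g$ can be recovered.

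Together with the generic for $\bT'\times\bY_0$, this gives a $j(\bM_n)$-generic filter $G^*$ over $M[\bC_n]$ which extends the $\bM_n$-generic. Thus $j$ lifts to
\[
j:N_2\to M_2=M[\bC_n][G^*],\qquad\text{and}\quad g\in M_2.
\]
In $N_2$, the poset $\bP$ is $\Lambda$-c.c.\ and $\bT_{n+1}$ is $\Lambda$-directed closed. Since $j\rs\bar\bT_{n+1}\in M$, the directed set $j[g]$ belongs to $M_2$. It has size less than $j(\Lambda)$, so it has a lower bound in $j(\bT_{n+1})$. Force below this bound over $W[\bX\times\bF\times\bY]$. Using also the generic for $j(\bP)$, lift the embedding to
\[
j:N_2[\bP\times\bT_{n+1}]\to M_2[j(\bP)\times j(\bT_{n+1})].
\]
The domain includes $W$. By Easton's lemma in $M_2$, every subset of $\Lambda$ in the target lies in $M_2[j(\bP)]\subseteq W[\bX\times\bF\times\bY]$. So $j\rs W$ witnesses (3).
\end{proof}

\section{The tree property at all double successors}\label{s4}

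Subsections \ref{ms}--\ref{basic} develop the Radin forcing in an abstract setting. We apply it in Subsections \ref{final}--\ref{complete}.

\subsection{Measure sequences}\label{ms}

Until the end of Subsection \ref{basic}, we fix the following data.
\begin{itemize}
\item A set $I\subseteq\kappa$ of inaccessible cardinals. We put $I^+=I\cup\{\kappa\}$.
\item Cardinals $\rho_\beta\ge\beta$ for $\beta\in I^+$, with $\rho_\beta^{<\beta}=\rho_\beta$, and with $2^{\rho_\alpha}<\beta$ whenever $\alpha<\beta$ are in $I^+$.
\item For $\alpha<\beta$ in $I^+$, a preorder $\bQ(\alpha,\beta)$ with underlying set $\rho_\beta$, in which any intersection of $2^{\rho_\alpha}$ dense open sets is dense.
\item An elementary $j:V\to M$ with critical point $\kappa$, such that $M$ is closed under $2^{\rho_\kappa}$-sequences, $\kappa\in j(I)$, $j(\rho)_\kappa=\rho_\kappa$, and $j(\bQ)(\alpha,\kappa)=\bQ(\alpha,\kappa)$ for $\alpha\in I$.
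\end{itemize}
Points and measure sequences at $\beta\in I^+$ are defined by simultaneous recursion on $\beta$.

\begin{definition}
A \emph{point} at $\beta$ is a triple $t=(v_t,e_t,q_t)$ such that:
\begin{enumerate}
\item $v_t$ is a measure sequence at some $\alpha_t\in I\cap\beta$;
\item $e_t:\rho_{\alpha_t}\to\rho_\beta$ is injective, and for every $\gamma\in I\cap\alpha_t$ it is an order embedding of $\bQ(\gamma,\alpha_t)$ into $\bQ(\gamma,\beta)$;
\item $q_t\in\bQ(\alpha_t,\beta)$.
\end{enumerate}
The set of points at $\beta$ is $\cX_\beta$. We let $t'\le t$ iff $v_{t'}=v_t$, $e_{t'}=e_t$ and $q_{t'}\le q_t$. The words \emph{open} and \emph{dense}, applied to subsets of $\cX_\beta$, refer to this order.
\end{definition}

For $t\in\cX_\beta$, $x\in\cX_{\alpha_t}$ and $A\subseteq\cX_\beta$, put
\[
t\circ x=(v_x,\ e_t\circ e_x,\ e_t(q_x)),\qquad t^{-1}A=\{x\in\cX_{\alpha_t}:t\circ x\in A\}.
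\]
We write $t\circ B$ for $\{t\circ x:x\in B\}$, and $t'\prec t$ for $t'\in t\circ\cX_{\alpha_t}$. Composition is associative, so $\prec$ is transitive. The map $x\mapsto t\circ x$ is an injective order embedding, so $t^{-1}A$ is open if $A$ is. None of these notions depends on $q_t$.

A \emph{stem} at $\beta$ is a finite sequence $s=\langle(t_i,A_i):i<n\rangle$ with $t_0\prec\dots\prec t_{n-1}$ in $\cX_\beta$ and $A_i\in\cF_{v_{t_i}}$, where $\cF_v$ is defined below. We write $s\prec t$ if $t_i\prec t$ for all $i$.

\begin{definition}\label{msdef}
A \emph{measure sequence} at $\beta$ is a pair $u=(\beta,\langle U_\xi:\xi<\lh(u)\rangle)$, where $0\le\lh(u)<(2^{\rho_\beta})^+$ and the following hold for every $\xi<\lh(u)$.
\begin{enumerate}
\item[(U1)] $U_\xi$ is a $\beta$-complete ultrafilter on $\cX_\beta$ containing every dense open set.
\item[(U2)] Given $x\in\cX_\beta$, $\gamma<\beta$ and $\eta<\rho_\beta$, $U_\xi$-almost all $t$ satisfy $x\prec t$, $\gamma<\alpha_t$ and $\eta\in\ran(e_t)$.
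\item[(U3)] If $A_s\in U_\xi$ for every stem $s$, then
$\triangle_sA_s=\{t:t\in A_s\text{ for all }s\prec t\}$ is in $U_\xi$.
\item[(U4)] Let $A\subseteq\cX_\beta$. If $A\in U_\zeta$ for all (respectively, some) $\zeta<\xi$, then for $U_\xi$-almost all $t$ the set $t^{-1}A$ belongs to all (respectively, some) of the measures of $v_t$.
\item[(U5)] If $B_t\in\cF_{v_t}$ for $U_\xi$-almost all $t$, then there is an open $A$, belonging to $U_\zeta$ for all $\zeta<\xi$, such that $B_t=t^{-1}A$ for $U_\xi$-almost all $t$.
\end{enumerate}
We let $\cF_u$ be the family of open subsets of $\cX_\beta$ which belong to every $U_\xi$.
\end{definition}

There are at most $\rho_\beta$ points and stems at $\beta$. The family $\cF_u$ is closed under intersections of fewer than $\beta$ sets and under diagonal intersections. If $\lh(u)=0$, then $\emptyset\in\cF_u$.

\begin{lemma}\label{exists}
There are a measure sequence $u$ at $\kappa$ of positive length and a point $t^*\in j(\cX_\kappa)$ such that $v_{t^*}=u$, $e_{t^*}=j\rs\rho_\kappa$, and $t^*\in j(A)$ for all $A\in\cF_u$.
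\end{lemma}

\begin{proof}
We define $U_\xi$ for $\xi<(2^{\rho_\kappa})^+$ by recursion. Suppose that $u_\xi=(\kappa,\langle U_\zeta:\zeta<\xi\rangle)$ is a measure sequence. By the assumptions on $j$, it is a measure sequence at $\kappa$ in $M$ as well. Moreover $(u_\xi,j\rs\rho_\kappa,q)\in j(\cX_\kappa)$ for every $q\in j(\bQ)(\kappa,j(\kappa))$.

For each dense open $O\subseteq\cX_\kappa$, the set of $q$ for which this point lies in $j(O)$ is dense open. The family of these sets belongs to $M$ and has size at most $2^{\rho_\kappa}$ there. Choose $q$ in all of them, and put
\[
t_\xi=(u_\xi,j\rs\rho_\kappa,q),\qquad U_\xi=\{A\subseteq\cX_\kappa:t_\xi\in j(A)\}.
\]
The choice of $q$ gives (U1). For $x\in\cX_\kappa$ we have $t_\xi\circ x=j(x)$. Hence the stems $\prec t_\xi$ are exactly the $j(s)$, and $t_\xi^{-1}j(A)=A$ for every $A\subseteq\cX_\kappa$. This gives (U2), (U3) and (U4). For (U5), take $A=j(t\mapsto B_t)(t_\xi)\in\cF_{u_\xi}$.

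The families $\cF_{u_\xi}$ decrease and have size at most $2^{\rho_\kappa}$. So $\cF_{u_\xi}=\cF_{u_{\xi+1}}$ for some $\xi>0$. Let $u=u_\xi$ and $t^*=t_\xi$.
\end{proof}

\subsection{Radin forcing with interleaved posets}

The following is a supercompact version of Radin's forcing \cite{radin}.

\begin{definition}
Let $u$ be a measure sequence at $\beta$. A condition in $\bR_u$ is a pair $(s,A)$, where $s$ is a stem at $\beta$ and $A\in\cF_u$. If $s=\langle(t_i,A_i):i<n\rangle$, then $(s',A')\le(s,A)$ iff:
\begin{enumerate}
\item $A'\subseteq A$.
\item For each $i<n$, $s'$ has an entry $(t,B)$ with $t\le t_i$ and $B\subseteq A_i$.
\item Every other entry $(t,B)$ of $s'$ satisfies $\{t\}\cup(t\circ B)\subseteq t_i\circ A_i$, where $i$ is least with $\alpha_t<\alpha_{t_i}$. If there is no such $i$, we require $\{t\}\cup(t\circ B)\subseteq A$.
\end{enumerate}
\end{definition}

The relation is transitive because all the sets involved are open. By (U2) and (U4), for every measure of $u$, almost every $t$ can be added to $(s,A)$ as a new last entry $(t,t^{-1}A)$. Likewise, for every measure of $v_{t_i}$ and almost every $x$, the entry $(t_i\circ x,x^{-1}A_i)$ can be inserted just before $(t_i,A_i)$.

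\subsection{Basic properties of $\bR_u$}\label{basic}

Conditions with the same stem form a centered set. So if $u$ is a measure sequence at $\beta$, then $\bR_u$ is a union of $\rho_\beta$ centered sets, and $|\bR_u|\le2^{\rho_\beta}$.

Suppose that $p=(\langle(t_i,A_i):i<n\rangle,A)$ and $m<n$. Write $t_i=t_m\circ x_i$ for $i<m$. The \emph{lower part} of $p$ at $t_m$ is
\[
(\langle(x_i,A_i):i<m\rangle,A_m)\in\bR_{v_{t_m}}.
\]
The \emph{upper part} consists of $t_m$, the later entries, and $A$. By the definition of the order, the two parts are extended independently. Thus $\bR_u$ below $p$ is a product, one factor being $\bR_{v_{t_m}}$ below the lower part.

Let $G$ be $\bR_u$-generic, and let $C$ be the set of all $\alpha_t$ for $t$ occurring in a stem of $G$. Each $\alpha\in C$ determines $v_t$ and $e_t$. We write $v_\alpha$ for this $v_t$, and $G\rs\alpha$ for the $\bR_{v_\alpha}$-generic filter given by the lower parts.

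\begin{lemma}\label{club}
The set $C$ is closed in $\beta$, and it is unbounded if $\lh(u)>0$. Let $\alpha\in C$.
\begin{enumerate}
\item[(a)] $\alpha$ is a limit point of $C$ iff $\lh(v_\alpha)>0$. In that case $|\rho_\alpha|\le\alpha$ in $V[G\rs\alpha]$.
\item[(b)] If $\alpha'$ is the next element of $C$, then $V[G\rs\alpha']=V[G\rs\alpha\times g]$, where $g$ is $\bQ(\alpha,\alpha')$-generic over $V[G\rs\alpha]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\gamma<\beta$ is not among the $\alpha_{t_i}$ of a condition. Take the set attached to the first entry above $\gamma$, or the top set if there is no such entry. Shrink it to the points $x$ with $\alpha_x>\gamma$. This forces that $\gamma$ is not a limit point of $C$. Hence $C$ is closed.

If $\lh(u)>0$, then (U2) and density show that $C$ is unbounded, and that $\rho_\beta$ is the union of the sets $\ran(e_t)$ for $t$ occurring in $G$. There are at most $\beta$ such sets, each of size less than $\beta$. Applied to $v_\alpha$, this gives (a) when $\lh(v_\alpha)>0$.

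If $\lh(v_\alpha)=0$, some condition in $G$ attaches the empty set to $\alpha$. Then nothing can be inserted just before that entry, so $\alpha$ is not a limit point. For (b), take such a condition for $\alpha'$. Its lower part has empty top set and last entry at $\alpha$. Factoring at that entry, the upper part ranges over a cone of $\bQ(\alpha,\alpha')$.
\end{proof}

Write $s\Vdash^*\varphi$ if $(s,A)\Vdash\varphi$ for some $A\in\cF_u$. The next lemma is the form of the Prikry property that we need. Its second half adapts the usual argument for Radin forcing, as presented in \cite{gitik}.

\begin{lemma}\label{prikry}
For every statement $\varphi$ there is $A^*\in\cF_u$ such that, whenever $t\in A^*$ and $s^\frown(t,B)\Vdash^*\varphi$, we have $s\Vdash^*\varphi$.
\end{lemma}

\begin{proof}
For a stem $s$ let
\[
E_s=\{t:s\prec t\text{ and }s^\frown(t,B)\Vdash^*\varphi\text{ for some }B\}.
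\]
This set is open. Let $E_s^\perp$ be the set of points with no extension in $E_s$. Then $E_s\cup E_s^\perp$ is dense open. So if $E_s$ belongs to no $U_\xi$, then $E_s^\perp\in\cF_u$ by (U1). Let $A^*$ be the diagonal intersection of the sets $E_s^\perp$ for these $s$. It remains to prove that $E_s\in U_\xi$ implies $s\Vdash^*\varphi$.

By another diagonal intersection, fix $A^0\in\cF_u$ such that
\begin{equation}\label{azero}
s'\Vdash^*\varphi\quad\Longrightarrow\quad(s',\{x\in A^0:s'\prec x\})\Vdash\varphi
\end{equation}
for every stem $s'$. Suppose $E_s\in U_\xi$. Choose a witness $B_t$ for each $t\in E_s$, and let $A^-$ be the set given by (U5). Define
\begin{align*}
O&=\{t:t^{-1}A^-\in\cF_{v_t}\},\\
E&=\{t\in O\cap E_s:s^\frown(t,t^{-1}A^-)\Vdash^*\varphi\},\\
A^+&=\{t:t^{-1}E\text{ belongs to some measure of }v_t\}.
\end{align*}
These sets are open, and $E\in U_\xi$. By (U4), $A^-\cap O\in U_\zeta$ for $\zeta<\xi$, and $A^+\in U_\zeta$ for $\zeta>\xi$. Hence
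\[
A=A^0\cap\big((A^-\cap O)\cup E\cup A^+\big)\in\cF_u.
\]
We show that every $r\le(s,A)$ is compatible with a condition forcing $\varphi$.

Let $(t_1,B_1),\dots,(t_m,B_m)$ be the entries of $r$ above those of $s$. After extending $r$, we may assume that for some $i$ we have $t_i\in E$ and $t_k\in A^-\cap O$ for all $k<i$. To see this, consider the least $i$ with $t_i\notin A^-\cap O$. If $t_i\notin E$, then $t_i\in A^+$, and we can insert just before $t_i$ a point $t_i\circ x$ with $x\in t_i^{-1}E$. If there is no such $i$, we add a point of $E$ at the end.

Now shrink $B_k$ to $B_k\cap t_k^{-1}A^-$ for $k\le i$, which is possible as $t_k\in O$. Using (U2), shrink the $B_k$ for $k>i$ and the top set, so that $t_i\prec x$ for all $x$ in $t_k\circ B_k$ and in the top set. For $k<i$ we then have
\[
\{t_k\}\cup(t_k\circ B_k)\subseteq\{x\in A^-:x\prec t_i\}=t_i\circ(t_i^{-1}A^-).
\]
So the resulting condition extends
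\[
\big(s^\frown(t_i,t_i^{-1}A^-),\ \{x\in A^0:t_i\prec x\}\big).
\]
This last condition forces $\varphi$, by \eqref{azero} and because $t_i\in E$.
\end{proof}

\begin{lemma}\label{subsets}
If $\alpha\in C$, then every subset of $\alpha$ in $V[G]$ lies in $V[G\rs\alpha]$.
\end{lemma}

\begin{proof}
We use induction on $\beta$. Let $p=(s,A)$ have an entry at $\alpha$ and force $\dot a\subseteq\alpha$. Let $t$ be the last point of $s$. It suffices to find an extension of $p$ forcing $\dot a\in V[G\rs\alpha_t]$, since the induction hypothesis applies to $v_t$ if $\alpha<\alpha_t$.

Let $l_0$ be the lower part of $p$ at $t$. For $l\le l_0$ and $q\le q_t$, let $s(l,q)$ be the stem with last point $(v_t,e_t,q)$ and lower part $l$. Let $\varphi$ range over the statements ``$\gamma\in\dot a$'' and ``$\gamma\notin\dot a$'' for $\gamma<\alpha$.

For each pair $(l,\varphi)$, consider the set of $q\le q_t$ such that either $s(l,q)\Vdash^*\varphi$, or $s(l,q')\not\Vdash^*\varphi$ for all $q'\le q$. It is dense open below $q_t$. There are at most $2^{\rho_{\alpha_t}}$ pairs, so some $q^*$ lies in all these sets. Since $2^{\rho_{\alpha_t}}<\beta$, there is $A'\subseteq A$ in $\cF_u$ which satisfies Lemma \ref{prikry} for every $\varphi$, and such that $(s(l,q^*),A')\Vdash\varphi$ whenever $s(l,q^*)\Vdash^*\varphi$.

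Given $l\le l_0$ and $\gamma<\alpha$, extend $(s(l,q^*),A')$ to force one of the two statements $\varphi$ about $\gamma$. Remove the entries above $\alpha_t$ one at a time, using Lemma \ref{prikry}. This gives $s(l',q')\Vdash^*\varphi$ for some $l'\le l$ and $q'\le q^*$. By the choice of $q^*$ and $A'$, we get $(s(l',q^*),A')\Vdash\varphi$. So for every $\gamma$, densely many $l'$ make $(s(l',q^*),A')$ decide ``$\gamma\in\dot a$''. Hence $(s(l_0,q^*),A')$ forces $\dot a\in V[G\rs\alpha_t]$.
\end{proof}

\begin{lemma}\label{inacc}
If $u$ is as in Lemma \ref{exists}, then $\kappa$ is inaccessible in $V[G]$.
\end{lemma}

\begin{proof}
By Lemma \ref{subsets} it is enough to prove regularity. Let $A^\infty=\bigcap_{A\in\cF_u}j(A)$. It belongs to $j(\cF_u)$, by the closure of $M$ and because $2^{\rho_\kappa}<j(\kappa)$. For $r=(s,A)\in\bR_u$, put
\[
r^+=(j(s)^\frown(t^*,A),A^\infty)\in j(\bR_u).
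\]
As $t^*\in j(A)$ and $t^*\circ A=j[A]$, we have $r^+\le j(r)$. The lower part of $r^+$ at $t^*$ is $r$, and its upper part does not depend on $r$.

Suppose that $p$ forces $\dot f:\delta\to\kappa$ to be cofinal, where $\delta<\kappa$. Some $p'\le p^+$ forces $j(\dot f)(\gamma)\ge\kappa$ for some $\gamma<\delta$. Extend the lower part of $p'$ at $\kappa$ to a condition $r\in\bR_u$ forcing $\dot f(\gamma)=\eta$ for some $\eta<\kappa$. Combine $r$ with the upper part of $p'$. The result lies below $p'$ and below $r^+\le j(r)$, so it also forces $j(\dot f)(\gamma)=\eta$. This is a contradiction.
\end{proof}

\subsection{The final model}\label{final}

Assume from now on the hypothesis of Theorem \ref{main}.

\begin{lemma}\label{prep}
There is a generic extension $V^*$ of $V$ with a set $I\subseteq\kappa$ of inaccessible cardinals and, for each $\alpha\in I$, an inner model $N_\alpha$ and two ladders $\vec b(\alpha)$, $\vec c(\alpha)$ of $N_\alpha$, such that the following hold. Write $\nu_\alpha=\sup_nb_n(\alpha)$, $\nu'_\alpha=\sup_nc_n(\alpha)$ and $\rho_\alpha=(\nu_\alpha^+)^{N_\alpha}$.
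\begin{enumerate}
\item[(a)] $\alpha<b_0(\alpha)$ and $\nu_\alpha<c_0(\alpha)$.
\item[(b)] $V^*$ is an extension of $N_\alpha$ by
\[
\bC^\alpha=\bC\big(\Add(b_2(\alpha),c_0(\alpha)),\rho_\alpha,\vec c(\alpha)\big)^{N_\alpha}
\]
followed by a $\nu'_\alpha$-closed forcing.
\item[(c)] If $\alpha<\beta$ are in $I$, then $\nu'_\alpha<\beta$ and $N_\alpha$ is an inner model of $N_\beta$.
\item[(d)] In $V^*$ there is $j:V^*\to M$ with critical point $\kappa$ and $\kappa\in j(I)$, such that $M$ is closed under $2^{\rho_\kappa}$-sequences, where $\rho_\kappa=j(\rho)_\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_0<c_1<\cdots$ be supercompact cardinals above $\kappa$. First force with Laver's iteration $\bP$ for $\kappa$ \cite{laver}. Then use a $\kappa$-directed closed forcing to make each $c_n$ indestructible under $c_n$-directed closed forcing (see \cite{apter} or \cite[Section 2.2]{six}). Call the resulting model $N$.

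In $N$ the sequence $\vec c$ is a ladder; the condition on its supremum is Solovay's theorem on SCH above a supercompact cardinal. The existence of a ladder above $\kappa$ is a $\Sigma_2$ statement, and so it reflects below the supercompact cardinal $c_0$. Fix a ladder $\vec b$ with $\kappa<b_0$ and supremum $\nu<c_0$. Let $V^*$ be the extension of $N$ by $\bC(\Add(b_2,c_0),\nu^+,\vec c)$. By Lemma \ref{chain}(c), $V^*=V[\bP*\dot\bS]$, where $\dot\bS$ is forced to be $\kappa$-directed closed.

Let $I$ be the set of inaccessible $\alpha<\kappa$ for which there are a model $N_\alpha\supseteq V[\bP_\alpha]$ and ladders satisfying (a) and (b), with $N_\alpha[\bC^\alpha]=V[\bP_{\alpha+1}]$ and $\nu'_\alpha\le|\bP_{\alpha+1}|^V$. Fix such witnesses.

Take $\theta$ much larger than $|\bP*\dot\bS|$. Laver's proof gives a normal fine measure on $P_\kappa(\theta)$ in $V^*$. It is derived from a lifting of an embedding $j_0:V\to M_0$, where $M_0$ is closed under $\theta$-sequences and $j_0(\bP*\dot\bS)$ consists of $\bP$, then $\dot\bS$ at stage $\kappa$, and then a $\theta$-closed forcing. The ladders $\vec b$ and $\vec c$ witness that $\kappa$ belongs to the image of $I$ under the lifted embedding. Hence $\kappa\in j(I)$, where $j$ is the ultrapower by the derived measure. Also $\rho_\kappa\le|\bP*\dot\bS|$, which gives (d). To get (c), intersect $I$ with a club.
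\end{proof}

Work in $V^*$. By (b) and Lemma \ref{chain}(c), $V^*$ and $N_\alpha$ have the same ${<}b_2(\alpha)$-sequences. In particular $\rho_\alpha^{<\alpha}=\rho_\alpha$. By (b) and Lemma \ref{chain}(a) at $n=1$, all subsets of $\rho_\alpha$ are added to $N_\alpha$ by a $c_0(\alpha)$-c.c.\ poset of size $c_1(\alpha)$, and $\bC^\alpha$ does add $c_1(\alpha)$ of them. Thus
\begin{equation}\label{power}
2^{\rho_\alpha}=c_1(\alpha).
\end{equation}
Let $\rho'_\alpha=(\nu_\alpha')^+$. For $\alpha<\beta$ in $I$, put
\[
\bB_{\alpha\beta}=\Add(c_2(\alpha),b_0(\beta))^{N_\alpha},\qquad
\bQ(\alpha,\beta)=\bC\big(\bB_{\alpha\beta},\rho'_\alpha,\vec b(\beta)\big)^{N_\beta}.
\]
This is legitimate. Indeed, term forcing, Lemma \ref{chain}(a) at $n=4$ and Easton's lemma in $N_\alpha$ show that $\bB_{\alpha\beta}$ is $c_3(\alpha)$-c.c.\ in $V^*$, and hence in $N_\beta$.

\begin{lemma}\label{sandwich}
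Let $\alpha<\beta$ be in $I$, let $\bQ=\bQ(\alpha,\beta)$, and let $\bB'=\Add(b_2(\beta),c_0(\beta))^{N_\beta}$.
\begin{enumerate}
\item[(a)] $N_\alpha[\bC^\alpha\times\bB_{\alpha\beta}]\subseteq V^*[\bQ]\subseteq N_\alpha[\bC^\alpha\times\bB_{\alpha\beta}\times\bE]$ for some $\bE$ which is $\nu'_\alpha$-closed in $N_\alpha$.
\item[(b)] $N_\beta[\bQ\times\bB']\subseteq V^*[\bQ]\subseteq N_\beta[\bQ\times\bB'\times\bE']$ for some $\bE'$ which is $\nu_\beta$-closed in $N_\beta$. The same holds with any poset of $N_\beta$ in place of $\bQ$.
\item[(c)] $\bQ$ has size at most $\rho_\beta$ and adds no ${<}c_2(\alpha)$-sequences to $V^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{chain}(a), $\bQ$ is a projection of $\bB_{\alpha\beta}\times\bE_0$, where $\bE_0$ is $\rho'_\alpha$-closed in $N_\beta$, and so in $V^*$. Thus $V^*[\bE_0]$ is a $\nu'_\alpha$-closed extension of $N_\alpha[\bC^\alpha]$. Let $\bE$ be the corresponding term forcing in $N_\alpha$.

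(b) The poset $\bC^\beta$ is a projection of the product of $\bB'$ and a $\rho_\beta$-closed poset. Let $\bE'$ be the product of this closed poset and the term forcing for the extension from $N_\beta[\bC^\beta]$ to $V^*$.

(c) The size is given by Lemma \ref{chain}(b). Since $\bB_{\alpha\beta}\times\bE$ is $c_2(\alpha)$-closed in $N_\alpha$, part (a), Lemma \ref{chain}(a) at $n=3$ and Easton's lemma put every ${<}c_2(\alpha)$-sequence of $V^*[\bQ]$ into $N_\alpha[\bC^\alpha]$.
\end{proof}

Pull back the separative quotient of $\bQ(\alpha,\beta)$ along a surjection from $\rho_\beta$. This gives an equivalent preorder on $\rho_\beta$. By \eqref{power} and Lemma \ref{sandwich}(c), any intersection of $2^{\rho_\alpha}$ of its dense open sets is dense. Put $\bQ(\alpha,\kappa)=j(\bQ)(\alpha,\kappa)$ for $\alpha\in I$. The requirements of Subsection \ref{ms} for $\beta=\kappa$ hold in $M$ by elementarity, and so in $V^*$ by the closure of $M$.

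Take $u$ as in Lemma \ref{exists}, and let $G$ be $\bR_u$-generic over $V^*$, with club $C$. Let $\alpha_0=\min C$, and let $G_\bL$ be generic over $V^*[G]$ for
\[
\bL=\bC\big(\Add(\omega,b_0(\alpha_0)),\omega_1,\vec b(\alpha_0)\big)^{N_{\alpha_0}}.
\]
Our final model is $W=V^*[G][G_\bL]$. Since $|\bL|\le\rho_{\alpha_0}$, Lemma \ref{inacc} shows that $\kappa$ is inaccessible in $W$.

\subsection{The tree property in $W$}

For $\beta\in C$, let $W^\beta=V^*[G\rs\beta][G_\bL]$. It is an extension of $V^*$ by $\bP^\beta=\bR_{v_\beta}\times\bL$. This poset is a union of $\rho_\beta$ centered sets, and it has size at most $c_1(\beta)$ by \eqref{power}. Note that $W^{\alpha_0}=V^*[\bL]$.

Write $\beta'$ for the next element of $C$ after $\beta$. By Lemma \ref{club}(b),
\begin{equation}\label{step}
W^{\beta'}=V^*[\bQ(\beta,\beta')][\bP^\beta].
\end{equation}
Lemma \ref{subsets}, applied to $\bL$-names, shows that every subset of $\beta'$ in $W$ lies in $W^{\beta'}$. Lemma \ref{sandwich}(c), applied to $\bP^\beta$-names, then shows that every subset of $\rho_\beta$ in $W$ lies in $W^\beta$.

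\begin{lemma}\label{tp1}
If $\beta\in C$ and $n\ge1$, then $W\models\TP(c_n(\beta))$.
\end{lemma}

\begin{proof}
By Lemma \ref{sandwich}(a), Theorem \ref{block} applies to $V^*[\bQ(\beta,\beta')]$ and the ladder $\vec c(\beta)$. The poset $\bP^\beta$ is ${<}c_0(\beta)$-centered and has size at most $c_1(\beta)$. By Theorem \ref{block}(a) and \eqref{step}, $\TP(c_n(\beta))$ holds in $W^{\beta'}$, and therefore in $W$.
\end{proof}

\begin{lemma}\label{tp2}
If $\beta\in C$ is not a limit point of $C$, then $W\models\TP(b_n(\beta))$ for all $n$.
\end{lemma}

\begin{proof}
It suffices to work in $W^\beta$. Suppose that $\beta=\alpha'$, so that $W^\beta=V^*[\bQ(\alpha,\beta)][\bP^\alpha]$. By Lemma \ref{sandwich}(b), Theorem \ref{block} applies to $V^*[\bQ(\alpha,\beta)]$ and the ladder $\vec b(\beta)$. The poset $\bP^\alpha$ has rank less than $\beta$, so it belongs to $N_\beta$, and its size is less than $\rho'_\alpha$. For $n\ge1$ use part (a) of the theorem. For $n=0$ use part (b), with $\sigma=\rho'_\alpha$, $\bS=\bP^\alpha$ and $\bH$ trivial.

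If $\beta=\alpha_0$, argue in the same way with $\bL$ in place of $\bQ(\alpha,\beta)$, with $\sigma=\omega_1$, and with the trivial poset in place of $\bP^\alpha$.
\end{proof}

\begin{lemma}\label{tp3}
If $\beta\in C$ is not a limit point of $C$, then $W\models\TP(c_0(\beta))$.
\end{lemma}

\begin{proof}
As in the previous proof, $W^\beta=V^*[\bP\times\bC]$, where $\bP,\bC\in N_\beta$, $|\bP|<\beta$, and $\bC$ is a forcing of Section \ref{s3} for the ladder $\vec b(\beta)$. In the notation of Lemma \ref{chain} for this $\bC$, put
\[
\bS=\bP\times\bC_4\times\bA_4,\qquad\bH=\bE_4,\qquad\sigma=b_3(\beta).
\]
In $N_\beta$, the poset $\bS$ is $\sigma$-c.c., $\bH$ is $\sigma$-closed, and both have size at most $\rho_\beta$. The first Cohen poset of $\bC^\beta$, namely $\Add(b_2(\beta),c_0(\beta))$, is $\sigma$-Knaster there. By Lemma \ref{sandwich}(a) and Theorem \ref{block}(b), $\TP(c_0(\beta))$ holds in $V^*[\bQ(\beta,\beta')][\bS\times\bH]$.

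Since $\bP\times\bC$ is a projection of $\bS\times\bH$, this model is an extension of $W^{\beta'}$ by a poset of size less than $c_0(\beta)$. By Lemma \ref{approx}, such a poset adds no cofinal branch to a $c_0(\beta)$-tree. So $\TP(c_0(\beta))$ holds in $W^{\beta'}$, and hence in $W$.
\end{proof}

\subsection{Completing the proof}\label{complete}

Let $\beta$ be a limit point of $C$. Each bounded subset of $\beta$ in $W$ lies in some $W^\alpha$ with $\alpha\in C\cap\beta$, where $\alpha$ depends only on the bound. Since $\beta$ is inaccessible in each such $W^\alpha$, it is a strong limit cardinal in $W$. By Lemma \ref{club}(a), $|\rho_\beta|=\beta$ in $W$. The poset $\bP^\beta$ is $c_0(\beta)$-c.c., so $\beta^+=c_0(\beta)$, and $\beta^{++}=c_1(\beta)$ by Lemma \ref{tp1}. Counting nice $\bP^\beta$-names and using \eqref{power}, we get $2^\beta=\beta^{++}$.

Next consider the intervals collapsed by $\bL$, by the $\bC^\beta$ and by the $\bQ(\beta,\beta')$, as described in Lemma \ref{chain}(b). Since $C$ is a club, every cardinal of $W$ in $(\omega_1,\kappa)$ is of one of the following kinds, for some $\beta\in C$:
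\begin{enumerate}
\item $c_n(\beta)$ with $n\ge1$;
\item $b_n(\beta)$ or $c_0(\beta)$, where $\beta$ is not a limit point;
\item $\nu_\beta$ or $\rho_\beta$, where $\beta$ is not a limit point;
\item $\nu'_\beta$ or $\rho'_\beta$;
\item $\beta$ or $c_0(\beta)$, where $\beta$ is a limit point.
\end{enumerate}
Those of kinds (1) and (2) have the tree property, by Lemmas \ref{tp1}--\ref{tp3}. In particular they are cardinals, so each cardinal of kind (3), (4) or (5) is a limit cardinal or the successor of one. Hence every double successor below $\kappa$ has the tree property.

The list also shows that the limit points of $C$ are exactly the limits of limit cardinals below $\kappa$. These are the cardinals $\aleph_{\omega^2\cdot\xi}$ with $0<\xi<\kappa$. This proves Theorem \ref{main}.

For Corollary \ref{cor}, cut $W$ at its least inaccessible cardinal. Every limit cardinal below $\kappa$ has cofinality $\omega$ or is strong limit, so the resulting model has no uncountable regular limit cardinals. Each of its regular cardinals above $\aleph_1$ is therefore a double successor or the successor of a singular cardinal. \qed

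\begin{remark}\label{last}
Let $\beta=\aleph_{\omega^2}^W$ be the first limit point of $C$. By the proof of Lemma \ref{club}, $\rho_\beta$ is in $W$ a countable union of sets from $V^*$ of size less than $\beta$. So every $V^*$-regular cardinal in $[\beta,\rho_\beta]$ has cofinality $\omega$ in $W$. Also $\rho_\beta$ is regular in $V^*$, and its successor there is $(\beta^+)^W$. Magidor and Sinapova \cite{ms} proved that these conditions imply $\square_{\beta,\omega}$ in $W$, which yields a special $\beta^+$-Aronszajn tree. A positive answer to Magidor's question along these lines would therefore need a different forcing at the limit points of the club.
\end{remark}

\end{document}
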